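# Shelah's categoricity conjecture for $L_{\omega_1,\omega}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that a sentence of $L_{\omega_1,\omega}$ which is categorical in one cardinal $\ge\beth_{\omega_1}$ is categorical in all of them. Nothing is assumed about amalgamation, maximal models, tameness or cardinal arithmetic. We develop stability theory for Ehrenfeucht–Mostowski blueprints, and then carry it over to arbitrary large models inside an ill-founded model of set theory.

## Annotated Content

§0 Introduction.

> [The theorem, the earlier work, and the plan of the proof.]

§1 What does categoricity say about blueprints?

> [A blueprint is viewed as a countable model with a group action. Each one extends to a generic one, and embeddings between generic blueprints are elementary.]

§2 Types and boundaries.

> [There are countably many types over a blueprint, and over the boundary of an independent cube of any dimension. This yields a standard model in each cardinal.]

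§3 Which arrays have a type?

> [Finite parts of blueprints are realized on large subsets of an arbitrary large model.]

§4 Building the isomorphism.

> [These realizations are glued together, and the model turns out to be standard.]

## 0 Introduction

Shelah conjectured that Morley's categoricity theorem holds for $L_{\omega_1,\omega}$ from the Hanf number $\beth_{\omega_1}$ on ([Sh83, Conjecture 2], [Sh00, Problem 6.9]). Morley's examples show that no smaller cardinal works for all sentences; see [Va19]. We prove the conjecture.

**Main Theorem.** *Let $\psi$ be a sentence of $L_{\omega_1,\omega}$ in a countable vocabulary, with exactly one model up to isomorphism in some cardinal $\lambda\ge\beth_{\omega_1}$. Then for some $\alpha<\omega_1$, $\psi$ is categorical in every cardinal $\ge\beth_\alpha$.*

Shelah [Sh83] proved categoricity transfer for excellent sentences, and Hart and Shelah [HaSh] showed that categoricity can stop at $\aleph_k$. Much of the later work added set-theoretical or model-theoretical hypotheses. Kolman and Shelah [KlSh] used a measurable cardinal. Shelah and Villaveces [ShVi], our starting point, approached the problem for abstract elementary classes with no maximal models, under GCH and diamonds. Vasey [Va19] obtained eventual categoricity for those classes from a strengthening of GCH. Shelah and Vasey [ShVa] obtained it for all abstract elementary classes from strongly compact cardinals. In ZFC, Vasey [Va17] treated universal sentences, with threshold $\beth_{\beth_{\omega_1}}$.

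The closest result is the recent preprint [OA1]. It proves eventual categoricity for abstract elementary classes in ZFC, with no specified threshold, and leaves the $\beth_{\omega_1}$ question open. Its companion [OA2] shows that under CH the Hanf number is *not* a threshold for abstract elementary classes, contrary to a claim in [Es]. Our theorem concerns sentences of $L_{\omega_1,\omega}$, and the proof uses none of these results.

We never amalgamate small models. Their place is taken by blueprints, which have functorial extensions obtained by changing the index order. These extensions play the part of the ultrapowers in [KlSh]. The proof of 1.3.2 follows the pattern of Lindström's test and of [Ku], and a related chain occurs in [OA1]. Good sets, independent systems and primary models come from [Sh83], and the use of a minimal type goes back to [BL]. Getting excellence by moving indices is in the spirit of [BHHKK]. Ill-founded models enter as a form of Morley's method [Mo], as in [BK].

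Besides textbook results (Ramsey, Erdős–Rado, Fodor, Fraïssé, Scott), we use only two classical theorems, both stated in 1.2.

## 1 What does categoricity say about blueprints?

### 1.1 Blueprints and orders

**Hypothesis 1.1.1.** Throughout, $\psi$ is categorical in $\lambda\ge\beth_{\omega_1}$. A *model* is a model of $\psi$. Submodels and embeddings are elementary for a fixed countable fragment containing $\psi$.

Let $G=\mathrm{Aut}(\mathbb Q,<)$, and let $G^m$ act on disjoint copies $Q_1,\dots,Q_m$ of $\mathbb Q$, the *coordinates*. In all our actions each element has a *support*: a finite subset of $\bigcup Q_i$ whose pointwise stabilizer fixes it. There is then a least support, and each orbit is a copy of some $\prod_i[Q_i]^{k_i}$. Maps are equivariant unless we say otherwise.

**Definition 1.1.2.**

1. An *$m$-order* is a linear order with an action of $G^m$. It is *f.g.* if it has finitely many orbits, and *fixed* if the action is trivial.
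2. An *$m$-blueprint* is a model $B$ with a nontrivial action of $G^m$, such that for each finite $s$ the elements supported by $s$ form a submodel. Blueprints are countable unless we say otherwise.

By direct limits, $B$ gives an Ehrenfeucht–Mostowski functor $B(I_1,\dots,I_m)$ on linear orders. Each $b\in B$ has *instances* $b(\bar x)$ there, obtained by substituting $\bar x$ for its support. If the $I_i$ are $k$-orders, then $G^k$ acts on the result, which we call a *pullback* of $B$. It extends $B$ when $I_i\supseteq Q_i$ for all $i$. We write
$$B(I)=B(I,\dots,I),\qquad B[I]=B(I,Q_2,\dots,Q_m),$$
and use the same notation for $m$-orders and for invariant subsets of $B$. The order $I\times I'$ is the sum of copies of $I'$ indexed by $I$.

Ramsey's theorem gives the following.

**(R)** Finitely many functions from sets $\prod_i[\omega]^{k_i}$ into a linear order are *homogeneous* on arbitrarily large finite boxes: the order between two values depends only on the relative position of the arguments. On a large enough box, this pattern defines a f.g. $m$-order.

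So f.g. $m$-orders $A_1,A_2$ amalgamate over a common suborder $A_0$: amalgamate $A_1(\omega)$ and $A_2(\omega)$ over $A_0(\omega)$ and apply (R). By compactness, arbitrary families of $m$-orders amalgamate. There are countably many f.g. $m$-orders, so they have a Fraïssé limit $J_m$. We put $J=J_1$ and fix copies of the $Q_i$ in $J_m$.

**Fact 1.1.3.**

1. If $O$ is a countable $k$-order which is not fixed, then $J(O(J_m))\cong J_m$. Hence $J(J_m)\cong J_m\cong J_m(J_m)$.
2. Let $X,X'$ be countable fixed orders with $X'\ne\emptyset$, and let $Q_0$ be a new coordinate. Then $J_m[X+Q_1]\cong J_m$ and $J_m[X+Q_0+X'+Q_1]\cong J_{m+1}$.

*Proof.* It suffices to find cofinally many f.g. suborders $A$ over which every f.g. $A'\supseteq A$ embeds.

(1) A nontrivial orbit $o\subseteq O$ is dense without endpoints, since its only equivariant self-map is the identity. For f.g. $K\subseteq J$, the order $K\times(Q_1+1+Q_1)$ embeds in $J$ over $K$. Substituting $o$ in the second factor, we see that cofinally many f.g. $O_1\subseteq J(O)$ are dense without endpoints.

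Let $A=O_1(A_1)$ with such an $O_1$ and f.g. $A_1\subseteq J_m$. Take an $\aleph_1$-saturated dense order $I\supseteq A_1(\omega)$ without endpoints. Then $O_1(I)$ is another such order, being interpretable in $I$. So $A'(\omega)$ embeds in it over $A(\omega)$. By (R), $A'$ embeds over $A$ in $O_1(A_1')$ for some f.g. $A_1'\supseteq A_1$. Embed $A_1'$ in $J_m$ over $A_1$.

(2) Let $A=K[\bar x+Q_0+\bar x'+Q_1]$, with $K\subseteq J_m$ f.g., $\bar x,\bar x'$ finite and $\bar x'\neq\emptyset$. For each increasing tuple $\bar y\bar y'$ from $\omega$ of the same shape, evaluate $A'$ with the interval between $\bar y$ and $\bar y'$ for $Q_0$, the interval above $\bar y'$ for $Q_1$, and $\omega$ elsewhere. Amalgamate all these linear orders with $K(\omega)$. By (R) there is a f.g. $K'\supseteq K$ such that $A'$ embeds over $A$ in $K'[\bar x+Q_0+\bar x'+Q_1]$. Embed $K'$ in $J_m$ over $K$. For the first isomorphism, omit $Q_0$ and $\bar x'$. $\square_{1.1.3}$

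### 1.2 Ill-founded universes

A *universe* is a countable $\omega$-model $\mathfrak V$ of the theory of $(H(\chi),\in,<^*)$ with countably many parameters, in which $\omega_1$ is ill-founded. Here $\chi$ is large and regular, $<^*$ is a well-order, and the parameters include all objects fixed beforehand. Universes exist by [LE]: a sentence of $L_{\omega_1,\omega}$ with a model in which some order has type $\omega_1$ has a countable model in which that order is ill-founded. To prove a statement about the parameters, it is enough to show that one universe believes it.

Elements of $\mathfrak V$ are *internal*. Seen from outside, an internal model or blueprint is a countable one. An ordinal of $\mathfrak V$ is *standard* if it lies in the well-founded part. There is no least nonstandard ordinal. So an internal set of standard ordinals has a standard bound, and each nonstandard ordinal exceeds $\alpha+\omega$ for some nonstandard $\alpha$.

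An internal set is *large over $\gamma$* if its internal size is at least $\beth_{\gamma+\alpha}$ for some nonstandard $\alpha$. It is *large* if it is large over $0$, equivalently over every standard ordinal. A *box* is a sequence $W=(W_1,\dots,W_m)$ of internal sets of ordinals. For $\gamma_1\le\dots\le\gamma_m$, it is large over $\bar\gamma$ if each $W_i$ is large over $\gamma_i$. An *array* on $W$ is an internal function on some $\prod_i[W_i]^{k_i}$.

Let $W$ be large over $\bar\gamma$. An array which ignores the first $i-1$ coordinates and takes at most $\beth_{\gamma_i}$ values is constant on a sub-box large over $\bar\gamma$. [Why? Cut $W_j$ down to size $\beth_{\gamma_j+\alpha_j+\omega}$, with $\alpha_j$ nonstandard and $\alpha_{j+1}\ge\alpha_j+\omega\cdot2$. Apply Erdős–Rado to the coordinates $m,m-1,\dots,i$, each time over all the earlier ones.]

An *ultrafilter* on $W$ will mean a decreasing $\omega$-sequence $u$ of such sub-boxes which makes each such array eventually constant. One exists because $\mathfrak V$ is countable. The ultrapower $\mathfrak V^u$ consists of the expressions $f(\bar x)$, with $f$ an array and $\bar x$ from $Q_1,\dots,Q_m$. A formula holds in it if it holds on some box of $u$. We write $[f]$ for $f(\bar x)$, and $M^u$ for the interpretation of an internal $M$.

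**Definition 1.2.1.** Let $\mathfrak U$ be a universe and $Y\in\mathfrak U$. An *extension of $\mathfrak U$ on $Y$* is a countable $\omega$-model $\mathfrak W\succ\mathfrak U$ with a nontrivial action of some $G^k$ fixing $\mathfrak U$, all of whose elements are $f(\bar w)$ with $f\in\mathfrak U$ and $\bar w$ from $Y^{\mathfrak W}$. It is *$\theta$-complete* if no set in $\mathfrak U$ of size $\le\theta$ gains elements.

By Łoś's theorem, $\mathfrak V^u$ is a $\beth_{\gamma_1}$-complete extension. In any extension the elements with a given support form an elementary submodel, since Skolem functions are definable. So extensions can be pulled back, and $M^{\mathfrak W}$ is a blueprint for each model $M\in\mathfrak U$ with $|M|\ge|Y|$.

Suppose $\mathfrak W$ is on $Y$ and $\mathfrak T$ is $2^{|Y|}$-complete. Their *product* $\mathfrak T\times\mathfrak W$ consists of the $f(\bar w)$ with $f\in\mathfrak T$ and $\bar w$ from $Y^{\mathfrak W}$. It satisfies $\varphi(f(\bar w))$ when $\mathfrak W$ puts $\bar w$ in $\{\bar y:\mathfrak T\models\varphi(f(\bar y))\}$, a set which belongs to $\mathfrak U$. It is an extension containing both factors and carrying both actions.

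Call a property $\Phi(x)$ of elements of an infinite internal structure *analytic* if it says that the structure with $x$, seen from outside, expands to a countable model of a given sentence of $L_{\omega_1,\omega}$. New sorts are allowed, and the sentence must be among the parameters. An extension $\mathfrak W$ on $Y$ is determined by the $G^k$-set $Y^{\mathfrak W}$ and the traces of its tuples on the internal subsets of the $Y^n$. So the existence of an extension on $Y$ for which $M^{\mathfrak W}$ has a given analytic property is again analytic.

**Fact 1.2.2.** For analytic $\Phi$ there is an internal ordinal-valued *rank* $\rho$ such that $\Phi(x)$ holds iff $\rho(x)$ is nonstandard. The same $\rho$ works in every universe $\mathfrak U\succ\mathfrak V$. Consequently:

1. If $\Phi$ fails for some member of an internal set, it fails for each member of least rank.
2. If analytic $\Phi,\Phi'$ are complementary in $\mathfrak V$, then $\Phi$ defines an internal set $R$. In every universe $\mathfrak U\succ\mathfrak V$, $\Phi$ implies $R$ and $\Phi'$ implies $\neg R$.

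*Proof.* By the Svenonius–Vaught theorem [Vau], on countable structures $\Phi$ says that the second player wins a certain closed game of length $\omega$. Its moves are elements and natural numbers, and its rules depend only on the sentence. Let $\rho(x)$ be the rank of the game as computed internally, truncated at $\omega_1$. If it is standard, the first player wins by lowering it. Otherwise the second player wins by keeping it nonstandard. This gives (1).

For (2) put $R=\{x:\rho(x)>\rho'(x)\}$. Then $\rho$ has a standard bound off $R$, and $\rho'$ has one on $R$. These bounds are countable in $\mathfrak V$, so they remain standard in $\mathfrak U$. $\square_{1.2.2}$

### 1.3 Generic blueprints

Fix a $1$-blueprint $F$, for instance $M^u$ for the model $M$ of size $\lambda$. Put $E_m=F(J_m)$. An $m$-blueprint is *generic* if it is isomorphic to $E_m$. The *hull* of $B$ is $\hat B=B(J_m)$. By 1.1.3(1), $(N,a)\cong(\hat N,a)$ for generic $N$ and finite $a$.

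A *reindexing* is a sequence $\bar O=(O_1,\dots,O_m)$ of f.g. $m$-orders such that each $O_i$ contains $Q_i$, has its supports in the first $i$ coordinates, and takes well-orders to well-orders.

**Claim 1.3.1.** Every hull is generic. If the last coordinate acts nontrivially on $B$, then some increasing union of pullbacks of $B$ along reindexings is generic.

*Proof.* Work in a universe. Choose a box of cardinals $\Lambda_1<\dots<\Lambda_m<\beth_{\omega_1}$, large over some $\bar\gamma$ with $\beth_{\gamma_{i+1}}\ge2^{\Lambda_i}$, and an ultrafilter $u$ on it. Let $I=(\lambda+1)\times I_0$, where $I_0$ is a $\Lambda_m^+$-saturated dense order without endpoints, of size $2^{\Lambda_m}$.

Every cut of a subset of $I$ of size $\le\Lambda_m$ contains an interval of a copy of $I_0$. So for f.g. $A\subseteq A'$ and $W\in u$, every internal embedding of $A(W)$ in $I$ extends to $A'(W)$. Hence $I^u\cong J_m$.

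By categoricity, $B(I)\cong F(I)\cong B(\Lambda_1,\dots,\Lambda_{m-1},\lambda)$. Taking ultrapowers,
$$\hat B\cong E_m\cong B(\Lambda_1^u,\dots,\Lambda_{m-1}^u,\lambda^u).$$
The choice of $\bar\gamma$ puts the supports of $\Lambda_i^u$ in the first $i$ coordinates. A f.g. suborder of $\lambda^u$ is realized by ordinals on a box with uncountable sides. So it takes well-orders to well-orders, in $\mathfrak V$ and therefore really. $\square_{1.3.1}$

Let $O$ be an $m$-order which is not fixed. A tuple of $E_1(O)$ is $\tau(\bar s)$, with $\tau$ from $E_1$ and $\bar s$ from $O$. Its *form* consists of $\tau$ and the quantifier-free type of $\bar s$, action included. The hull of $E_1(O)$ is $F(J(O(J_m)))$. So by 1.1.3(1) the form determines the hull with the tuple, up to isomorphism.

An array into $E_1(\lambda)$ *has a form* on a box if it equals $\tau(\bar s)$ there, with $\tau$ constant and $\bar s$ homogeneous. This can always be arranged by shrinking.

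We regard a blueprint as a structure, with predicates for supports and function symbols for a countable dense subgroup of $G^m$.

**Theorem 1.3.2 (Model completeness).** Every embedding between generic $m$-blueprints is elementary for $L_{\omega_1,\omega}$.

*Proof.* We use induction on formulas. The only case needing work is $\varphi=\exists y\,\varphi_0$, where all such embeddings preserve $\varphi_0$. They then preserve $\varphi$ upwards.

Say $a$ is *settled* in $B$ if $\hat B\models\varphi(a)$, or if no embedding of $\hat B$ into a generic blueprint makes $\varphi(a)$ true. Every tuple becomes settled in some extension, and it stays settled in further ones. We must show that all tuples of a generic blueprint are settled. It is enough to prove:

$(*)$ For every $B$, reindexing $\bar O$ and tuple $c$ of $B(\bar O)$, there is $B_1\supseteq B$ such that $c$ is settled in $B_1(\bar O)$.

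Indeed, starting from $E_m$ and applying $(*)$ $\omega$ times, we reach a blueprint all of whose pullbacks along reindexings have only settled tuples. Then 1.3.1 finishes the proof.

For $(*)$, let $c$ be an instance of $b\in B$. Work in a universe, with $\theta=\beth_\gamma$ large and $\Lambda<\beth_{\omega_1}$ large over $\gamma$. Each internal sequence $h$ of order embeddings $h_i:O_i(\theta)\to\Lambda$ turns $c$ into an array $c\circ h$ on $(\theta,\dots,\theta)$ with values in $M_0=B(\lambda)$. There are fewer than $\lambda$ such $h$. We treat them in turn along an internal continuous chain of models of size $\lambda$.

Given $M_i$ and the next $h$, identify $M_i$ with $E_1(\lambda)$. Choose a large box $Y=Y^h$ on which $c\circ h$ has a form $\tau(\bar s)$. Let $O$ be the $m$-order generated by $\bar s$, so that $O(Y)\subseteq\lambda$. Put $O'=(O+1)\times(Q_m+1)$, identifying the points of $O$ with the last points of their blocks. Let $Y^+=(Y_1,\dots,Y_{m-1},Y_m+\lambda)$. Since $\lambda$ is well-ordered, it embeds in $O'(Y^+)$ over $O(Y)$. Take $B^h\supseteq E_1(O')$ in which $\tau(\bar s)$ is settled; such a choice for each form is among our parameters. Let $M_{i+1}=B^h(Y^+)\supseteq M_i$.

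Identify the union $M$ of the chain with $E_1(\lambda)$. The array of instances of $b$ has a form on a box $Z$ inside $\Lambda$ with sides of size $>\theta$. Let $u$ be an ultrafilter on $Z$, and let $B_1=M^u\supseteq B$. As the $O_i(\theta)$ are well-orders, some $h$ maps into $Z$. Let $u'$ be an ultrafilter on $Y^h$. Then $B^h$ embeds in $M^{u'}$, so $[c\circ h]$ is settled in $M^{u'}=E_1(\lambda^{u'})$. It has the same form as $c$ has in $B_1(\bar O)=E_1(\lambda^u(\bar O))$. So $c$ is settled there. $\square_{1.3.2}$

**Definition 1.3.3.** The *type* $\mathrm{tp}(a)$ of a finite tuple of a blueprint $B$ is the isomorphism type of $(\hat B,a)$. A *type over* a countable set $A$ is a coherent choice of $\mathrm{tp}(y,c)$ for the finite $c\subseteq A$. A *formula* is a type over a finite set. We write $a\equiv_Aa'$ for equality of types over $A$.

We use the following freely.

- There are countably many types. Embeddings preserve them, so they also make sense in uncountable blueprints.
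- Generic blueprints are homogeneous and realize all formulas over their finite subsets. A countable set with the latter property is a generic blueprint. So countable directed unions of generic blueprints are generic.
- Every coherent assignment of types to the finite tuples of a countable set is realized in a generic blueprint.
- The type of $a$ determines the types of its instances in any pullback, because isomorphisms pull back. If the action on a pullback is trivial, we compute types after enlarging the orders.

## 2 Types and boundaries

### 2.1 Stability

Indiscernibility in an $m$-order refers to quantifier-free types, action included. Each entry of an indiscernible sequence is monotone in the index.

**Claim 2.1.1.** Let $B$ be an $m$-blueprint of size $\le\aleph_1$, with tuples $a_\alpha$ for $\alpha<\omega_1$. There is a stationary $S$ such that for each finite $c$, $\mathrm{tp}(a_\alpha,c)$ is eventually constant on $S$. Hence $B$ realizes only countably many types over a countable set.

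*Proof.* Work in a universe and identify $B(\lambda)$ with $E_1(\lambda)$. The tuples of $B$ become arrays. Pass to a stationary set on which the $a_\alpha$ have one support, and choose a large box $Y$ on which all pairs of them have forms. By Fodor's lemma there is a stationary $S$ on which $a_\alpha=\tau(\bar s_\alpha)$ with one $\tau$, and the values of the $\bar s_\alpha$ on a sufficiently big finite sub-box form an indiscernible sequence of tuples of ordinals. By homogeneity, $\langle\bar s_\alpha:\alpha\in S\rangle$ is indiscernible on all of $Y$.

Choose an internal sequence of large boxes $Y^k\subseteq Y$ such that all tuples of $B$ with support of size $\le k$ have forms on $Y^k$. Fix $c$ and a big enough $k$. The form of $(a_\alpha,c)$ on $Y^k$ is decided by comparing finitely many fixed ordinals with ordinals monotone in $\alpha$. So it is eventually constant. An ultrafilter $u$ on $Y^k$ embeds $B$ in $E_1(\lambda^u)$, so this form determines the type. $\square_{2.1.1}$

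**Claim 2.1.2 (Convergence).** In any pullback of a blueprint, let $\tau(\bar s_i)$, $i\in I$, be instances of one tuple along an indiscernible sequence. For each finite $c$, all but finitely many of them have the same type over $c$.

*Proof.* Passing to the hull of the blueprint, we may assume that the pullback is some $F(O)$. Let $\bar t$ list the arguments of $c$. The quantifier-free type of $\bar s_i\bar t$ determines $\mathrm{tp}(\tau(\bar s_i),c)$, and by monotonicity it is constant on each of finitely many intervals.

Suppose two infinite intervals give different types. Stretch the sequence to order type $\mathbb Q$, put a copy of $\bar t$ at each of $\aleph_1$ irrational cuts, and amalgamate. Applying $F$ contradicts 2.1.1. $\square_{2.1.2}$

A tuple of $N[1+Q_1]$ will be written $e(z)$, where $e\in N$ and $z$ is the new fixed point.

**Theorem 2.1.3.** Every type over a generic $N$ is realized in $N[1+Q_1]$.

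*Proof.* Let $a\in N'\supseteq N$ realize the type. Build a continuous chain $\langle N_\alpha:\alpha<\omega_1\rangle$ of generic blueprints with $(N_\alpha,N_{\alpha+1},a_\alpha)\cong(N,\hat N',a)$. Thus $N_{\alpha+1}$ contains a copy of $\hat N_\alpha$ over $N_\alpha$. Let $B$ be the union, and continue in the universe and notation of the proof of 2.1.1. Let $p$ be the eventual type of the $a_\alpha$ over $B$. For $\alpha\in S$ in an internal club, $a_\alpha$ realizes $p\restriction N_\alpha$.

Take an ultrafilter $u$ on $Y$ and pull $B(\lambda^u)=E_1(\lambda^u)$ back along $J_m$. We get $B(L)=F(K)$, where $L=\lambda^u(J_m)$ and $K\cong J_m$. Let $\alpha_0<\alpha_1<\cdots$ be the first $\omega$ elements of $S$.

Stretch the sequence $\langle\bar s_\alpha\rangle$ to order type $1+Q_1+1$, with ends $\bar s_{\alpha_0}$ and $\bar s_{\alpha_1}$, and let $G^m$ act on the index as well. This gives a f.g. $m$-order, which we embed in $K$ over the two ends. Call the inner terms $\bar s(y)$, and put $e=\tau(\bar s(y))$ with $y$ below the rest of the support. In the pullback along $\omega+Q_1$, the tuples $\bar s(z)$ for $z\in\omega$, followed by the $\bar s_\alpha$ for $\alpha\ge\alpha_1$, are indiscernible. This is because each entry of $\bar s(z)$ lies between the corresponding entries of $\bar s_{\alpha_0}$ and $\bar s_{\alpha_1}$. By 2.1.2:

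$(*)$ For $c$ in any pullback extending $B(L)$, $\mathrm{tp}(e(z),c)=\mathrm{tp}(a_\alpha,c)$ for all but finitely many $\alpha\in S$.

So $e(z)$ realizes $p$. Choose $\delta$ above all the $\alpha_n$ with $e\in N_\delta(L)$, and $\alpha>\delta$ in $S$ and in the club. Then $\mathrm{tp}(a_\alpha/N_\alpha)$ is realized in a pullback of $N_\alpha$. This proves that every type over a generic blueprint is realized in a pullback of it. Passing to hulls, the same holds over every blueprint.

Now embed $N_\delta(L)$ in $N_{\delta+1}$ over $N_\delta$, and let $e'$ be the image of $e$. The type of any $c\in B$ over this copy of $N_\delta(L)$ is realized in a pullback. So $(*)$ gives $\mathrm{tp}(e'(z),c)=\mathrm{tp}(a_{\alpha_n},c)$ for almost all $n$. Hence $e'(z)\in N_\alpha[1+Q_1]$ also realizes $p$. $\square_{2.1.3}$

Let $e(z)$ realize the type $p$ over a generic $N$. For a set $A$ in a blueprint extending $N$, put $p|A=\mathrm{tp}(e(z)/A)$. We regard these types together as one *global type*, *based on* $N$. A *Morley sequence* in $p$ over $N$ is a sequence with $a_i\models p|Na_{<i}$.

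**Fact 2.1.4.**

1. The global type does not *split* over $e$: $\mathrm{tp}(e,c)$ determines $p|c$. It is the only extension of $p$ which does not split over some finite subset of $N$.
2. If $a\models p|Nc$ and $q=\mathrm{tp}(c/N)$, then $c\models q|Na$. So Morley sequences can be permuted.
3. A type over $A\supseteq N$ has the form $p|A$, for some $p$ over $N$, iff it is finitely satisfiable in $N$.

*Proof.* (1) The first statement is preservation of types under pullback. The second holds since $N$ realizes all formulas.

(2) Realize $q$ by $e'(z')$. By 2.1.2, the type of $e(z)$ over $Ne'(z')$ is the same for $z<z'$ and $z>z'$.

(3) By (2), $a\models p|Nc$ says that $a$ has the same type over $c$ as each $a'\in N$ with $a'\equiv_{e'}a$, and likewise after adding elements of $N$ to $c$. Both directions follow. $\square_{2.1.4}$

A countable set is *good* if there are countably many types over it. Blueprints are good by 2.1.3, and adding finitely many elements preserves goodness. The next fact is as in [Sh83].

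**Fact 2.1.5.** Let $A$ be good.

1. Every nonempty set of types over $A$ has a member isolated in it by a formula.
2. Every generic $N\supseteq A$ contains a generic $R\supseteq A$ which is *constructible*: it has an $\omega$-enumeration over $A$ with each element's type isolated over $A$ and the earlier ones. Such an $R$ is *atomic* over $A$, meaning that all its tuples have isolated types, and it embeds over $A$ in every generic blueprint containing $A$.
3. Every type over $A$ extends to every countable superset.

*Proof.* If (1) fails, a binary tree of formulas exhausting $A$ gives $2^{\aleph_0}$ types. For (2), realize each formula by an isolated type, using (1). For (3), first extend the type to $R$, and then use the global type. $\square_{2.1.5}$

A global type $p$ of a single fixed element is *minimal* if there is a formula $D$ with this property: for each generic $N$ containing its parameters, $p|N$ is the only extension of $D$ not realized in $N$. Minimal types exist over every generic blueprint. Indeed, apply 2.1.5(1) to the unrealized types of fixed elements, and recall that any two generic blueprints containing the parameters are isomorphic over them. If $p$ is based on $N$, then by 2.1.4(1) we can take $D$ over $N$.

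### 2.2 Boundaries are good

**Definition 2.2.1.** An *$n$-system* is an increasing family $\langle N_s:s\subsetneq\{1,\dots,n\}\rangle$ of generic sub-blueprints of one blueprint. Put $\partial N_s=\bigcup_{t\subsetneq s}N_t$. The system is *independent* if for each $s$, finite $v\subseteq N_s$ and finite $u_t\subseteq N_t$, there are $u_t'\subseteq N_{t\cap s}$ with $\langle u'_t\rangle\equiv_v\langle u_t\rangle$.

We often use the following *lifting* principle. Suppose each tuple of $A'\supseteq A$ has, over any finite subset of $A$, the type of a tuple of $A$. Then a formula isolating a type over $A$ isolates one over $A'$. The reason is that whether it decides the type over $u$ depends only on the type of $u$ over its parameters.

**Theorem 2.2.2.** The union of an independent $n$-system of $m$-blueprints is good.

*Proof.* We use induction on $n$, for all $m$ at once. The case $n=1$ is 2.1.3, so let $n\ge2$.

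Let $X=X^-+X^+$ be a sum of two fixed copies of $\mathbb Q$. Label the points of $X^+$ by the subsets of $\{1,\dots,n\}$ containing $n$, and those of $X^-$ by the other subsets, each label being dense in its part. Let $X_s$ be the set of points with label contained in $s$. Write $E=E_m$.

**Step 1: reduction to one system.** Given $\langle N_s\rangle$, put $N'_s=N_s[X_s+Q_1]$. These are generic by 1.1.3(2). Types over $\bigcup N_s$ extend to $\bigcup N'_s$ by pulling back a realization, so it suffices to treat the new system. It is independent: first move each point with label $\ell\not\subseteq s$ to one with label $\ell\cap s$, preserving the order of the finitely many points involved, and then pull back the independence of $\langle N_s\rangle$.

Moreover, $N'_s$ realizes every type over $\partial N'_s\cup v$, for finite $v\subseteq N'_s$. [Why? That set is good by induction. It lies in some $N_s[X^0+Q_1]$, where $X^0\subseteq X_s$ has only finitely many points with label $s$. Extend the type to this blueprint and realize it in $N_s[X^0+z+Q_1]$. By 2.1.2 we can replace $z$ by a new point with label $s$ above the other arguments from $X^0$.]

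Any two independent systems with this last property have a type-preserving bijection $f$ between their unions. We build it face by face, in an order extending inclusion. A back-and-forth extends $f$ from $\partial N'_s$ to $N'_s$, and we must check the type of $v\in N'_s$ with a tuple $u$ from the earlier faces.

Take $R\subseteq N'_s$ constructible over $\partial N'_s$. Choose $e\in R$ over which $\mathrm{tp}(v/R)$ does not split, and $d\in\partial N'_s$ over which $\mathrm{tp}(e/\partial N'_s)$ is isolated. Tuples of $\partial N'_s$ with the same type over $d$ have the same type over $e$, hence over $v$. By independence, some $u'\in\partial N'_s$ has $u'\equiv_du$, and every such $u'$ has $u'\equiv_vu$. The same holds in the second system, for the images of $v,R,e,d$. So $f$ preserves $\mathrm{tp}(v,u)$.

It therefore suffices to show that $A_0=\bigcup_sE[X_s+Q_1]$ is good.

**Step 2: inserting a coordinate.** Let $Q_0$ be a new coordinate and put
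$$A=\bigcup_sE[X_s^-+Q_0+X_s^++Q_1].$$
We show that every type over $A_0$ extends to $A$. Let $a\in B\supseteq A_0$ realize it.

The arguments of a finite $u\subseteq A$ lie in $K[\bar x^-+Q_0+\bar x^++Q_1]$, for some f.g. $K\subseteq J_m$ and finite $\bar x^\pm\subseteq X^\pm$. Choose $z\in X^-$ with label $\emptyset$ above $\bar x^-$. Choose also an embedding $\phi$ of $K[Q_1\times(1+Q_1)]$ in $J_m$ over $K$, and pull it back along $X+Q_1+Q_0$. In $u$, replace each $w\in Q_0$ by the point $w$ of the block following $z$, and apply $\phi$. The resulting tuple $u^{\phi,z}\subseteq A_0[Q_1+Q_0]$ has the type of $u$, and it agrees with $u$ on the entries from $A_0$. Define the extension on $u$ to be $\mathrm{tp}(a,u^{\phi,z})$, computed in $B[Q_1+Q_0]$.

Coherence follows once we show that the choices do not matter. It is enough to compare $(\phi,z)$ and $(\phi',z')$ with $z<z'$. Only finitely many elements of $A_0$ are involved, so we may take $a$ in the generic $E[X+Q_1]$. Replace $Q_0$ by $\omega+\omega$ copies of itself. Evaluate $u^{\phi,z}$ on the first $\omega$ copies and $u^{\phi',z'}$ on the others.

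The arguments form an indiscernible sequence. To see this, choose tuples $\bar z_1<z<\bar z_2<\bar z_3<z'<\bar z_4$ in $X^-$ above $\bar x^-$, and substitute them for the $Q_0$-variables. By monotonicity, an entry from the first half lies between its values at $\bar z_1$ and $\bar z_2$. One from the second half lies between its values at $\bar z_3$ and $\bar z_4$. These values are fixed by $\phi$ and $\phi'$, and they decide all comparisons between the halves. Now 2.1.2 shows that both choices give the same type.

**Step 3: repeating an automorphism.** Put
$$T=E[X^-+Q_0+X^++Q_1],\qquad \Phi=E[X^-+Q_0+Q_1].$$
Let $\Psi$ be the union of the faces of $A$ with $n\in s$, so that $A=\Phi\cup\Psi$. As in Step 1, $T$ realizes every type over $\Phi\cup v$ for finite $v\subseteq T$, by 1.1.3(2) and 2.1.3. So tuples of $T$ with the same type over $\Phi$ are conjugate over $\Phi$.

With another new coordinate $Q'$, put
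$$T^*=E[X^-+Q_0+Q'\times X^++Q_1],$$
and define $\Psi^*$ likewise from the $X_s^\pm$. The hulls of the faces of $\Psi^*$ form an independent $(n-1)$-system, by moving labelled points. So $\Psi^*$ is good. For $a\in T$, let $a^*\in T^*$ be $a$ placed in one copy of $X^+$. We claim:

$(\otimes)$ For each finite $d'\subseteq\Psi^*$ there is a finite $d\subseteq\Psi$ such that, for $a\in T$, $\mathrm{tp}(a/\Phi d)$ determines $\mathrm{tp}(a^*/\Phi d')$.

Let $\eta$ be an automorphism of $T$ over $\Phi$. For $x\in Q'$, regard $T^*$ as the value of the functor $T$ at $Q_0+Q'_{<x}\times X^+$ and $Q'_{>x}\times X^++Q_1$. Then $\eta$ induces an automorphism $\eta^x$ of the model $T^*$. It fixes every element not involving the $x$-th copy, and it never makes an element involve another copy.

On elements involving only the copies $x_1<\dots<x_k$, put $\eta^*=\eta^{x_1}\circ\dots\circ\eta^{x_k}$. This is a well-defined equivariant embedding of $T^*$ over $\Phi$, and $\eta^*(a^*)=(\eta a)^*$. For each copy $x$ that it involves, $d'$ is an instance of a tuple $d_x\subseteq\Psi$. If $\eta$ fixes these finitely many $d_x$, then $\eta^*$ fixes $d'$. This proves $(\otimes)$.

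**Step 4: counting.** Fix a finite $v\subseteq T$ and a type $r$ over $\Phi v$. We show that for some finite $d\subseteq\Psi$, some extension of $r$ to $\Phi vd$ has exactly one extension to $Av$.

By 2.1.5(1) and $(\otimes)$, there are $a_0\in T$ realizing $r$ and a finite $d_0\subseteq\Psi$ such that $\mathrm{tp}((av)^*/\Psi^*)$ is the same for all $a\in T$ with $a\equiv_{\Phi vd_0}a_0$. It suffices to show that $\mathrm{tp}(a_0/\Phi vd_0)$ has only countably many extensions $t$ to $Av$; the tree argument then applies. To ease notation, include $v$ in the tuples $a$ and $a_0$.

Each restriction of $t$ to a set $\Phi d$ is realized in $T$. By $(\otimes)$ these realizations define a type $t^*$ over $\Phi\cup\Psi^*$. It determines $t$, and its restriction to $\Psi^*$ is the type of $a_0^*$. Realize it by some $a'$.

For $c\in T$, let $\check c\in\Phi$ be obtained by moving the $X^+$-arguments of $c$ into $Q_1$, below the others. If $d\subseteq\Psi$, then $\check d\subseteq\Phi\cap\Psi^*$. As $\Psi^*\cup a'$ is good, some extension contains a tuple $b$ with
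$$(a',b)\equiv_{\Psi^*}(a_0^*,\check a_0).$$
We claim that $\mathrm{tp}(b/\Phi)$ determines $t$. This is enough, since $\Phi$ is good.

Let $d\subseteq\Psi$ and $c\subseteq\Phi$ be finite. Choose $c'$ in the hull of $T^*$ with $(a',b,d^*,\check d,c)\equiv(a_0^*,\check a_0,d^*,\check d,c')$. It has no $Q'$-variables. Pull back, replacing $Q'$ by the fixed order $\omega$ and $Q_1$ by $\omega\times X^++Q_1$. We now have $\omega+\omega$ consecutive copies of $X^+$, hence of $(a_0,d)$. Each of the first $\omega$ copies has, with $c'$, the type that $t$ prescribes for $(y,d,c)$. The others are instances of $(\check a_0,\check d)$, so their type with $c'$ is determined by $\mathrm{tp}(b,\check d,c)$. By 2.1.2 the two types are equal, which proves the claim.

**Step 5.** By Step 4 we can build a generic $R=A\cup\{a_i:i<\omega\}\subseteq T$ such that each $\mathrm{tp}(a_i/Aa_{<i})$ is determined by its restriction to $\Phi$ and a finite set. Those smaller sets are good. So, given a realization of any type over $A$, we can adjoin copies of the $a_i$ one at a time, by 2.1.5(3). Every type over $A$ therefore extends to $R$, and $A$ is good. $\square_{2.2.2}$

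### 2.3 The standard models

**Construction 2.3.1.** Let $E$ be a generic $1$-blueprint. Let $q$ be a type over $E$ of a fixed element, not realized in $E$, and realize it by $b(z)$. For finite linear orders $X$ we define generic $P(X)\subseteq E[X+Q_1]$, functorially and by induction on $|X|$. Identify $x\in X$ with $b(x)$ and call it a *generator*; the generators form a Morley sequence. Put $P(\emptyset)=E$, and let $P(X)$ be constructible over $\partial P(X)\cup X$.

Fix one construction for each size $n$. Its elements are the *terms* of arity $n$, and each has an *occurrence* on every $n$-element set of generators. An occurrence has finitely many *parameters*, over which its type is isolated. They are elements of $E$, generators, and earlier occurrences on subsets of its own set.

A set of elements of $E$, generators and occurrences is *closed* if it contains the generators and parameters of its occurrences. A *chart* is a map from a closed set into a blueprint which preserves types on the elements of $E$ together with the generators, and on each occurrence together with its parameters.

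**Claim 2.3.2.** Charts preserve types, and $\langle P(s):s\subsetneq X\rangle$ is independent. So by 2.2.2 the construction never stops.

*Proof.* Suppose all charts on a finite closed set $C$ preserve types, and let $s$ be a set of generators. We get a chart on $C$ as follows. Keep everything that lies on $s$. Send the other generators into $E$ by finite satisfiability. Then realize each remaining occurrence on $t$ inside $P(t\cap s)$, in order. This is the map required for independence.

We prove the first assertion by induction on $|C|$. Remove from $C$ an occurrence $a$ of greatest arity which is last on its set $s$. By the previous paragraph, the rest of $C$ can be mapped, preserving types, into $\partial P(s)\cup s$ and the earlier occurrences on $s$, fixing the parameters of $a$. By lifting, the formula of $a$ decides its type over the rest of $C$. $\square_{2.3.2}$

Extend $P$ to all linear orders by direct limits. Let $\Pi(X)$ be the submodel of $G$-fixed elements of $P(X)$. By 2.3.2, $P(X)$ is atomic over $E\cup X$, and $P(X+x)$ is atomic over $P(X)\cup\{x\}$. Also $P(s)\cap P(t)=P(s\cap t)$, so $\Pi$ is the functor of the $1$-blueprint $\Pi(Q_1)$.

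If $O$ is a $k$-order, then $G^k\times G$ acts on $P(O)$. Charts always refer to types for the last factor.

**Fact 2.3.3.** Let $N$ be a $(k+1)$-blueprint. Suppose that for each finite $s\subseteq Q_1\cup\dots\cup Q_k$, the elements whose support in these coordinates lies in $s$ form a generic blueprint for the last coordinate. Then every equivariant chart into $N$ whose domain includes $E\cup O$ extends to an equivariant embedding of $P(O)$.

*Proof.* Go through the terms in order. For one occurrence in each orbit, realize its formula in the part of $N$ supported by its generators, and translate. $\square_{2.3.3}$

**Claim 2.3.4 (There is one dimension).** Let $R\subseteq N$ be generic $1$-blueprints, $c\in N\setminus R$ a fixed element, and $p$ a minimal type based on $R$. Then some element of $N$ realizes $p|R$ and has isolated type over $R\cup\{c\}$.

*Proof.* Let $D$ be a formula over $R$ witnessing minimality. Suppose no element of $D\setminus R$ has isolated type over $R\cup\{c\}$. Build $P$ from $E=R$ and $q=\mathrm{tp}(c/R)$. For finite $X$ and a new generator $x$, we have $(P(X),x)\cong(R,c)$ over the parameters of $D$. By atomicity and induction, no $P(X)$ contains an element of $D\setminus R$.

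Let $G$ act diagonally on $P(J)$. This blueprint contains $R$ and the generic $\Pi(J)$. The type $p$ is finitely satisfiable in $\Pi(\emptyset)$, so it is based on $\Pi(J)$. Hence it is realized by some $e(z)$ with $e\in\Pi(J)$. This is a fixed element of $\Pi(J[1+Q_1])$, so it lies in $P(X)$ for a finite set $X$ of fixed points. It belongs to $D\setminus R$, a contradiction. $\square_{2.3.4}$

From now on $P$ and $\Pi$ are built from a minimal type $p$. For a fixed order $X$ put
$$S(X)=\Pi(X+J),\qquad S_m(X)=\Pi\bigl(X+J(Q_1+\dots+Q_m)\bigr).$$
So $S_m(X)$ is the pullback of $S(X)$ along $Q_1+\dots+Q_m$. The fixed part $S(\kappa)^G$ is the *standard model* of size $\kappa$.

**Theorem 2.3.5.** Let $X$ be countable.

1. $S_m(X)$ is generic, and the $S_m(s)$, for finite $s\subseteq X$, satisfy the independence condition of 2.2.1.
2. $X$ is a Morley sequence over $S(\emptyset)$ in a minimal type, which we again call $p$.
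3. For finite $s\ne\emptyset$, $S_m(s)$ is atomic over $\partial S_m(s)\cup s$. The isolating formulas also isolate types over $s\cup\bigcup_{t\not\supseteq s}S_m(t)$.

*Proof.* Put $L=J(Q_1+\dots+Q_m)$. First note:

$(\dagger)$ No element of $P(O)$ realizes $p|E\cup O$.

Indeed, that type is finitely satisfiable in $E$ without being realized there, so it is not isolated.

(1) Let $<,<'$ be invariant orders on one $G^m$-set $O$. By 2.3.3, $P(O,<')$ embeds equivariantly in $P(O,<)$ over $E\cup O$. By $(\dagger)$ and 2.3.4 the image includes $\Pi(O,<)$. So $\Pi(O)$ depends only on the $G^m$-set $O$. Both $X+L$ and $J_m$ have infinitely many orbits of each kind, so $S_m(X)\cong\Pi(J_m)$. The latter is generic, as $\Pi(J)\cong F(J)$ and $J(J_m)\cong J_m$.

For independence, let the given tuples involve only the f.g., non-fixed suborder $L_0\subseteq L$. Map $X\setminus s$ injectively to fixed points of $L\setminus L_0$. Extend this, with the identity on $P(s+L_0)$, to an equivariant chart, realizing each occurrence in $P$ of the images of its generators. Then restrict to $\Pi$.

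(2) In $P(X+J)$ with the diagonal action, $p$ is based on $\Pi(J)$, as in 2.3.4. A generator $x\in X$ satisfies $D$ and lies outside the hull of $P((X\setminus\{x\})+J)$. So it realizes $p$ over that hull.

(3) By (1) and 2.2.2 there is $R\subseteq S_m(s)$ constructible over $\partial S_m(s)\cup s$. Suppose $R\ne S_m(s)$. Pull back along $J$ in all coordinates, and put $L'=L(J)$. We obtain generic $1$-blueprints
$$\Pi(L')\subseteq R'\subsetneq\Pi(s+L'),\qquad s\subseteq R',$$
and $R'$ misses a fixed element. Work in $P(s+L')$ with the diagonal action. Again $p$ is based on $R'$, so by 2.3.4 some fixed $x\in\Pi(s+L')$ realizes $p|R'$.

Let $e\subseteq E$ be finite. Over any given finite subset of $E\cup\Pi(L')$, we can move $s$ to fixed points near the left end of $L'$, preserving types. So $\mathrm{tp}(e/\Pi(s+L'))$ does not split over a finite subset of $\Pi(L')$. By symmetry, $x$ realizes $p|R'\cup E$. But $x\in P(O)$ for a set $O\subseteq R'$ of fixed generators, contradicting $(\dagger)$. The last assertion follows from (1) by lifting. $\square_{2.3.5}$

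**Definition 2.3.6.** An *$S$-term* of arity $n$ is an orbit of $S(n)\setminus\partial S(n)$. Fix finite sets $\tau^0\subseteq\tau^1\subseteq\cdots$ exhausting the $S$-terms, with arities $\le k$ in $\tau^k$, such that the following holds for $n\ge1$ and $m\le2(k+2)!$:

> The instances in $S_m(n)$ of the $n$-ary members of $\tau^k$ have their joint type over $\partial S_m(n)\cup n$ isolated by a formula whose parameters are generators and instances of members of $\tau^k$ of smaller arity.

These instances form finitely many orbits, so 2.3.5(3) lets us arrange this by downward induction on $n$. For finite $t$, let $\tau^k_t\subseteq S(t)$ consist of $t$ and the copies of the members of $\tau^k$ on subsets of $t$. We treat finitely many orbits as a finite tuple.

## 3 Which arrays have a type?

### 3.1 An internal basis

**Hypothesis 3.1.1.** $\mathfrak V$ is a universe whose parameters include the objects fixed above, and $\nu$ is a nonstandard countable ordinal of $\mathfrak V$. We put $\beta=\nu\cdot4$ and $\Lambda=\beth_{\nu\cdot\omega}$. Finally, $M$ is an internal model of size $\ge\Lambda$.

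Let $Y_0=\beth_\nu$ and $Y_1=\beth_{\nu\cdot2}$. A *test* is a $\beth_\beta$-complete extension of $\mathfrak V$ on $\Lambda$. A *probe* over a universe $\mathfrak U\succeq\mathfrak V$ is an extension of $\mathfrak U$ on $Y_0$ with one coordinate.

Let $\mathfrak A$ be the internal structure whose elements are the functions $Y_1^n\to M$, for $n<\omega$. For each formula $\varphi$ of the fragment, each distribution of the variables $\bar y$ and each set $A$ of tuples from $Y_1$, it has the relation
$$\{\bar y:M\models\varphi(f_1(\bar y_1),\dots,f_l(\bar y_l))\}=A.$$
The *$\nu$-type* of a tuple of $\mathfrak A$ is its back-and-forth type of rank $\nu$, computed internally. There are at most $\beth_{\nu\cdot3+1}$ types of ranks $\le\nu$, so tests add no new types or relations.

Let each of $\mathfrak T,\mathfrak T'$ be a test or $\mathfrak V$ itself. Suppose $\bar f\in\mathfrak A^{\mathfrak T}$ and $\bar f'\in\mathfrak A^{\mathfrak T'}$ have the same $\nu$-type. Agreement up to some nonstandard rank is a back-and-forth system, so an external isomorphism takes $\bar f$ to $\bar f'$. Hence:

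**(K)** For each extension $\mathfrak W$ of $\mathfrak V$ on $Y_1$, there is an isomorphism $M^{\mathfrak T\times\mathfrak W}\cong M^{\mathfrak T'\times\mathfrak W}$, equivariant for the action on $\mathfrak W$, which takes each $\bar f(\bar w)$ to $\bar f'(\bar w)$.

By a chain of length $Y_1^+$, choose an internal submodel $M_0\subseteq M$ with $Y_1\le|M_0|\le\beth_\beta$ and the following property. For all tuples $c$ from $M$ and $\bar f$ with values in $M_0$, some $c'$ from $M_0$ gives $(c',\bar f)$ the $\nu$-type of $(c,\bar f)$.

**Claim 3.1.2.** There is a nonempty internal $X^0\subseteq M$ with the following property. For every universe $\mathfrak U\succeq\mathfrak V$ and probe $\mathfrak W$ over $\mathfrak U$, the set $(X^0)^{\mathfrak U}$ is maximal among the subsets of $M^{\mathfrak U}$ which are Morley sequences in a minimal type over the hull of $M_0^{\mathfrak W}$.

*Proof.* Fix a $2^{Y_0}$-complete ultrapower $\mathfrak T$ of $\mathfrak V$ on $Y_1$, with one coordinate. Let $\mathfrak W$ be a probe over $\mathfrak V$, and give $\mathfrak T\times\mathfrak W$ the diagonal action. For a tuple $c$ from $M$, (K) shows that the type of $c$ over the hull of $M_0^{\mathfrak T\times\mathfrak W}$ is finitely satisfiable in $M_0$. So the types of $c$ over the hulls of $M_0^{\mathfrak W}$ and $M_0^{\mathfrak T}$ determine the same global type.

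Whether $c$ is a Morley sequence in a minimal type therefore does not depend on the probe. Both this property and its negation are then analytic. By 1.2.2(2) it defines an internal set $R$, which is correct for all probes over all $\mathfrak U$. Let $X^0$ be internally maximal with all its injective tuples in $R$.

The pullback $\mathfrak W(J)$ is a probe over its fixed part. There $M_0\ne M$, so by 2.3.4 a minimal type is realized. Thus $X^0\neq\emptyset$. $\square_{3.1.2}$

### 3.2 Steady arrays

From now on boxes lie in $\Lambda$ and are large over some $\bar\gamma$ with $\gamma_1\ge\beta$. Their ultrapowers are tests.

**Definition 3.2.1.** Let $b$ be a tuple in an $m$-blueprint $B$. A corresponding tuple $a$ of arrays from a box $W$ into $M$ is a *steady copy* of $b$ if, for every test $\mathfrak T$, the map $b(\bar x)\mapsto a(\bar x)$ from $B(W_1^{\mathfrak T},\dots,W_m^{\mathfrak T})$ to $M^{\mathfrak T}$ is well defined and preserves types. Its domain is the set of all instances of the entries of $b$.

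This depends only on $\mathrm{tp}(b)$, and it passes to sub-boxes. Failure to be steady is analytic, so 1.2.2(1) lets us choose steady copies internally.

**Theorem 3.2.2.** Let $u$ be an ultrafilter on $W$, and $a$ a finite tuple of arrays into $M$. On some box of $u$, $a$ is a steady copy of $[a]\in M^u$.

*Proof.* Fix a probe $\mathfrak W$ over $\mathfrak V$ which is a pullback along $J$. For a test $\mathfrak T$ put $N_{\mathfrak T}=M^{\mathfrak T\times\mathfrak W}$. Being a pullback along $J$ in the last coordinate, it satisfies the hypothesis of 2.3.3. It contains the generic $E'=M_0^{\mathfrak W}=M_0^{\mathfrak T\times\mathfrak W}$.

The product $\mathfrak T\times\mathfrak W$ is a probe over its part fixed by the last factor. Let $O_{\mathfrak T}$ be $X^0$ as computed in that part. By 3.1.2 it is a maximal Morley sequence over $E'$ in a minimal type $q$. This type does not depend on $\mathfrak T$, as $X^0\ne\emptyset$. Let $P',\Pi'$ be built from $E'$ and $q$. For any invariant order on $O_{\mathfrak T}$, 2.3.3 gives an equivariant embedding of $P'(O_{\mathfrak T})$ in $N_{\mathfrak T}$. By 2.3.4 and maximality, its image includes $M^{\mathfrak T}$.

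Apply this to $\mathfrak T=\mathfrak V^u$. Choose an invariant closed set with finitely many orbits whose image contains $[a]$. For a big $n$, fix $\bar z$ with $n$ points in each coordinate, and let $C$ be the part of the closed set supported by $\bar z$. Write the image of $C$ as $\bar f(\bar z)(\bar w)$, where $\bar f$ is an array of tuples of $\mathfrak A$. We choose the entries for elements of $E'$ independent of $\bar z$, and those for generators with values in $X^0$. We include the instances of $a$ on $\bar z$ as constant functions. Take $W'\in u$ on which the $\nu$-type of
$$\langle\bar f(\bar y):\bar y\subseteq\bar x\rangle$$
is the same for all $\bar x$ with $2n$ points in each coordinate.

Let $\mathfrak T'$ be any test and $\bar L=(W')^{\mathfrak T'}$. In $P'(O_{\mathfrak T}(\bar L))$, send each copy $C(\bar y)$ of $C$ to $\bar f(\bar y)(\bar w)\in N_{\mathfrak T'}$. By (K), this map is well defined and preserves types for the last factor on any two copies. So it is injective on generators and respects the formulas of the occurrences. With the identity on $E'$, it is an equivariant chart.

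Order $O_{\mathfrak T'}$ invariantly so as to extend the order of the generators used, and extend the chart to $P'(O_{\mathfrak T'})$ by 2.3.3. Restricting to $\Pi'$, we see that the instances of $a$ have the same types in $M^{\mathfrak T'}$ as their preimages have in $\Pi'(O_{\mathfrak T}(\bar L))$. By pulling back the first embedding, these are their types in $M^u(\bar L)$. $\square_{3.2.2}$

**Claim 3.2.3 (Realization).** Let $u$ be an ultrafilter on a box $W$ large over $\bar\gamma$. Let $b$ be a tuple of arrays into $M$, and $a'$ a tuple in a blueprint extending $M^u$. Then on some sub-box large over $\bar\gamma$ there are arrays $a$ such that $(a,b)$ is a steady copy of $(a',[b])$.

*Proof.* By 1.3.1, $\mathrm{tp}(a'/[b])$ is realized by an instance of some $[a_0]$ in $M^u(\bar O)$, for a reindexing $\bar O$. By 3.2.2, $(a_0,b)$ is steady on some $W'\in u$. Choose a nonstandard $\alpha$ with $\theta_i=\beth_{\gamma_i+\alpha}<|W'_i|$ for all $i$. Then $O_i(\bar\theta)$ is a well-order of size $\theta_i$, so it has an internal embedding $h_i$ into $W'_i$. The new box consists of the images of the suborders $\theta_i\subseteq O_i(\bar\theta)$, and $a$ is the chosen instance of $a_0$ composed with $h$. In each test the $h_i$ become equivariant order embeddings, so steadiness is inherited. $\square_{3.2.3}$

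### 3.3 Joining blocks

A *block* is an internal subset of $\Lambda$ which is large over $\beta$. It has *scale* $r<\omega$ if its size is at least $\beth_{\beta+\nu\cdot r}$. A block of scale $r+1$ is large over $\beta+\nu\cdot r$.

Finitely many blocks can be shrunk, keeping each large over a given ordinal, so that they are *separated*: of any two, one lies wholly below the other. For this, take subsets of distinct regular order types and pass to final segments.

Let $B$ be a $1$-blueprint and $a$ a tuple in it. For $\sigma\subseteq\{1,\dots,m\}$, let $a_\sigma$ be the set of instances of entries of $a$ in $B(Q_1+\dots+Q_m)$ which use only coordinates in $\sigma$. For blocks $W_1<\dots<W_m$, a steady copy of $a_{\{1,\dots,m\}}$ on the box is the same thing as a steady copy of $a$ on $\bigcup W_i$.

**Claim 3.3.1 (Absorption).** Let $U\subseteq a_\sigma$ be invariant, and let $k,k'$ be adjacent in $\sigma$. Suppose $U$ is closed under moving all $Q_k$-variables into $Q_{k'}$, preserving order. Let $U^-$ be its part with no $Q_k$-variables. If $f$ is a type-preserving map of $U$ into an $m$-blueprint, and $c$ there has no $Q_k$-variables, then $\mathrm{tp}(f(U^-),c)$ determines $\mathrm{tp}(f(U),c)$.

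*Proof.* We may assume that $f$ is the identity and $c$ lies in the hull of $B(Q_1+\dots+Q_m)$. Say $k'<k$; the other case is symmetric. Pull back, replacing $Q_{k'}$ by $Q_{k'}+\omega\times Q_k$ and $Q_k$ by $\omega\times Q_k$. We get $\omega+\omega$ copies of $Q_k$, hence copies $U_i$ of $U$ along an indiscernible sequence. For $i<\omega$, $U_i$ consists of instances of $U^-$, so $\mathrm{tp}(U^-,c)$ determines $\mathrm{tp}(U_i,c)$. For $i\ge\omega$, this type is $\mathrm{tp}(U,c)$. Apply 2.1.2. $\square_{3.3.1}$

**Fact 3.3.2.** Let $a$ be steady on a block $W$, and $c$ a tuple from $M$. Then $\mathrm{tp}([a],c)$ is the same for all ultrafilters on $W$. It is an internal function of $c$, uniformly for an internal family of steady tuples.

*Proof.* By 3.2.2, two ultrafilters give blocks on which $(a,c)$ is steady. Separate them, and take an ultrafilter on the resulting box. By 3.3.1, $(a_{\{1,2\}},c)$ has the same type there as in the pullback along $Q_1+Q_2$ of its type on the first block. So both blocks give one type. For the last assertion, use 1.2.2(1) to choose, for each $c$, a sub-block and a type of which $(a,c)$ is a steady copy.

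To make the set of candidates internal, we may restrict to sub-blocks of size $\ge\beth_{\beta+\alpha}$, with $\alpha$ nonstandard and all the given blocks large over $\beta+\alpha$. $\square_{3.3.2}$

The next claim is a form of Kan's horn-filling condition.

**Claim 3.3.3 (Filling).** Let $b\subseteq a$ be tuples in $B$, and $K$ a simplicial complex on $\{1,\dots,m\}$. Let $f$ map $b_{\{1,\dots,m\}}\cup\bigcup_{\sigma\in K}a_\sigma$ into a generic $m$-blueprint, preserving types on each of these sets separately. Suppose the part of $K$ inside $\rho\subseteq\{1,\dots,m\}$ is a cone: all its maximal simplices contain one vertex $v$. Then $f$ extends so as to preserve types on $a_\rho$ too.

*Proof.* Add the missing subsets $\sigma\ni v$ of $\rho$ in order of size. When we reach $\sigma$, the part of $a_\sigma$ on which $f$ is defined is
$$b_\sigma\cup\bigcup_{k\in\sigma,\ k\ne v}a_{\sigma\setminus\{k\}}.$$
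By genericity it suffices to show that $f$ preserves types on this set.

List the $k\ne v$ from the outside in, so that the neighbour $k'$ of $k$ in $\sigma$ on the side of $v$ has not been listed before $k$. Suppose $f$ preserves types on the union $U$ of $b_\sigma$ and the $a_{\sigma\setminus\{i\}}$ for $i$ listed before $k$. Then $U$ is closed under moving $Q_k$ into $Q_{k'}$, and $U^-\subseteq a_{\sigma\setminus\{k\}}$. By 3.3.1, $f$ preserves types on $U\cup a_{\sigma\setminus\{k\}}$. $\square_{3.3.3}$

## 4 Building the isomorphism

Hypothesis 3.1.1 remains in force. We shall map the fixed part of $S(X)$ onto $M$, for a suitable $X\subseteq M$. The formulas isolating fixed elements have parameters which are not fixed, and these must be represented by arrays. Each finite subset of $X$ forces its own shrinking of the blocks, so we keep several blocks and join them by 3.3.3. Each shrinking also loses scale, so at every stage we move to larger blocks.

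### 4.1 The base and the generators

We choose internally bounded blocks $W_0<W_1<\cdots$, with $W_k$ of scale $2k+4$, together with:

- a steady copy of $\tau^k_\emptyset$ on $W_k$;
- a block $W_k'\subseteq W_k$ of scale $k+3$, and a steady copy of $\tau^{k+1}_\emptyset$ on $W_k'\cup W_{k+1}$ agreeing with the copies on $W_k$ and $W_{k+1}$.

Each step is possible by 3.2.3, applied to $W_k$ and a bounded block of scale $2k+7$ above it. The recursion takes a candidate of least rank at each step. By 1.2.2(1) and external induction, all its choices are steady.

By 3.3.2, these arrays assign to each tuple $c$ from $M$ a type over $S(\emptyset)$, and the assignment is internal. Let $X\subseteq M$ be an internally maximal Morley sequence in $p$ over $S(\emptyset)$ in this sense. Well-order $X$ internally in type $|X|$.

### 4.2 Patches

Fix $k$ and a new symbol $*$. A *face* is a finite $s\subseteq X\cup\{*\}$ with at most $k+1$ points of $X$. Put $\tau_s=\tau^k_s$ if $*\notin s$, and $\tau_s=\tau^{k+1}_{s\setminus\{*\}}$ if $*\in s$.

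**Definition 4.2.1.** A *patch* for $s$ consists of separated blocks and a steady copy of $\tau_s$ on their union, which sends each $x\in s\cap X$ to itself. The blocks are labelled as follows.

- There is one *small* block for each maximal chain of faces from $\emptyset$ to $s$.
- If $*\in s$, there is also one *big* block for each maximal chain from $\{*\}$ to $s$.

Patches for $t\subseteq s$ *cohere* if the following holds. Each block of $s$ whose label contains $t$ lies inside the block of $t$ labelled by the initial part of that chain. Moreover, on the union of these blocks, the copy of $\tau_s$ extends the copy of $\tau_t$.

From 4.1 we have coherent patches for $\emptyset$ and $\{*\}$. The first has the block $W_k$. The second has the small block $W_k'$ and the big block $W_{k+1}$. We always use these two, so small blocks lie below big ones.

**Theorem 4.2.2.** Let $s\ne\emptyset,\{*\}$ be a face. Suppose its proper subfaces have coherent patches, with small blocks of scale $r+1$ and big blocks of scale $r'+1$, where $r\le r'$. Then $s$ has a patch cohering with them, with small blocks of scale $r$ and big blocks of scale $r'$.

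*Proof.* For each label for $s$, take the block of the corresponding maximal subface, and separate these blocks. Let $\mathfrak b$ be the resulting ordered set of $m\le2(k+2)!$ blocks. As a box it is large over $\beta+\nu r$ on the small sides and over $\beta+\nu r'$ on the big ones. Take an ultrafilter $u$ on it, and let $N$ be the hull of $M^u$.

For $t\subsetneq s$, let $\mathfrak b_t$ be the set of blocks whose label contains $t$. These sets are disjoint for incomparable faces, and along any chain they have a common member. The patch for $t$ gives a type-preserving map of $(\tau_t)_{\mathfrak b_t}$ into $N$. By coherence these maps agree; let $f$ be their union, with the identity on $s\cap X$. We extend $f$ so that it preserves types on $(\tau_t)_{\mathfrak b}$, taking the faces $t\subseteq s$ in order of size.

Suppose the proper subfaces of $t$ have been treated. Put
$$b=(t\cap X)\cup\bigcup_{t'\subsetneq t}\tau_{t'}.$$

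**First, $f$ preserves types on $b_{\mathfrak b}$.** This is clear if $t$ is $\emptyset$ or $\{*\}$. Otherwise start with the generators and the terms of arity $0$, which form $\tau_\emptyset$ or $\tau_{\{*\}}$. On one block whose label contains that face, they have the right joint type by the choice of $X$. By repeated use of 3.3.1, they have it on all of $\mathfrak b$.

Next add the terms on the nonempty subsets of $t\cap X$, in order of size. By 2.3.6, the terms of $b$ on such a subset lie, together with their isolating parameters, in a single $\tau_{t'}$ with $t'\subsetneq t$. So their images satisfy the isolating formula, and by 2.3.5(3) types are still preserved.

**Second, $f$ extends to $(\tau_t)_{\mathfrak b}$.** If $t=s$, this follows from the genericity of $N$. If $t\ne s$, then $f$ is already given on $\tau_t$ over the complex $K$ generated by the $\mathfrak b_{t'}$ with $t\subseteq t'\subsetneq s$. We enlarge $K$ to the full simplex by 3.3.3.

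For a nonempty chain $c$ of faces strictly between $t$ and $s$, put $\mathfrak b_c=\bigcap_{t'\in c}\mathfrak b_{t'}$ and $\rho_c=\mathfrak b_c\cup\mathfrak b_t$. Add the simplices $\rho_c$, longer chains first. At each step, the part already present inside $\rho_c$ is a cone on any $v\in\mathfrak b_c\cap\mathfrak b_t$. [Why? The simplices $\mathfrak b_t$, the earlier $\rho_{c'}$, and the $\mathfrak b_{t'}$ with $t'\in c$ all contain $v$. For any other $t'$, the set $\mathfrak b_{t'}\cap\rho_c$ lies in $\rho_{c\cup\{t'\}}$ if $c\cup\{t'\}$ is a chain, and in $\mathfrak b_t$ if it is not.] After these steps every maximal simplex includes $\mathfrak b_t$, so we can add $\mathfrak b$.

We end with a type-preserving map on $(\tau_s)_{\mathfrak b}$ extending the given arrays. By 3.2.3 it is realized steadily on a sub-box of the required scales, with the given arrays unchanged. $\square_{4.2.2}$

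**Construction 4.2.3.** At *stage $k$* we have coherent patches for all $t\subseteq X$ with $|t|\le k$. They are copies of the $\tau^k_t$, with blocks of scale $k+4$. Stage $0$ is given by $W_0$.

Given stage $k$, use 4.2.2 to supply patches for all remaining faces, in order of size. A new face of size $j\le k+2$ receives small blocks of scale $k+4-j$ and big blocks of scale $2k+7-j$. For stage $k+1$, assign to $t$ the patch of $t\cup\{*\}$ restricted to its big blocks. These have scale $k+5$, and the patch for $\emptyset$ is the one on $W_{k+1}$.

We carry out this recursion inside $\mathfrak V$. For each face it takes a candidate of least rank among those with the prescribed scales and coherence. By 1.2.2(1) and external induction on $k$ and $j$, every patch it chooses is steady.

### 4.3 Every large model is standard

A fixed element of $S(X)$ is represented in the patches by an array with no variables, that is, by an element of $M$. By coherence, this element is the same in all patches that contain it. So we have an internal map
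$$g:S(X)^G\longrightarrow M.$$
Every finite subset of its domain lies in one patch, so $g$ is an embedding.

**Theorem 4.3.1.** The embedding $g$ is onto.

*Proof.* Seen from outside, $X$ and $M$ are countable, and $R=S(X)$ is generic. For finite $w\subseteq R$ and $c\subseteq M$, define $\mathrm{tp}(w,c)$ using any patch that contains a copy of $w$. By 3.3.2 and coherence, this does not depend on the patch; successive stages are compared through the faces containing $*$. Realize these types in one generic blueprint $N\supseteq R\cup M$. There each fixed $w\in R$ equals $g(w)$.

Suppose $c\in M\setminus R$. By 2.3.4, some realization of $p|R$ in $N$ has its type over $R\cup\{c\}$ isolated by a formula over $w\cup\{c\}$, with $w\subseteq R$ finite. By 3.2.3, applied to a block of a patch containing $w$, an element $x\in M$ satisfies this formula. So $x$ realizes $p|R$. Then $x\notin X$, and $X\cup\{x\}$ is a Morley sequence over $S(\emptyset)$ in the sense of 4.1. This contradicts the maximality of $X$. $\square_{4.3.1}$

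**Conclusion 4.3.2.** For some $\alpha<\omega_1$, every model of size $\kappa\ge\beth_\alpha$ is isomorphic to $S(\kappa)^G$.

*Proof.* Otherwise there are counterexamples above every $\beth_\alpha$ with $\alpha<\omega_1$, and a universe $\mathfrak V$ believes this. Choose a nonstandard countable $\nu$ and an internal counterexample $M$ of size $\ge\beth_{\nu\cdot\omega}$. By 4.3.1, $\mathfrak V$ contains an isomorphism of $M$ with $S(X)^G$, where $X$ has order type $|X|=|M|$. This is a contradiction. $\square_{4.3.2}$

Since $S(\kappa)^G$ is a model of size $\kappa$ for every infinite $\kappa$, the Main Theorem follows.
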